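\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\title{Hamilton cycles in random directed hypercubes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\numberwithin{equation}{section}
\newtheorem{maintheorem}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\dQ}{\vec{Q}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\bin}{Bin}

\begin{document}
\maketitle

\begin{abstract}
In 1993 Bollob\'as, Gotsman and Shamir found the limiting probability that a random subdigraph of the directed $n$-cube is strongly connected. The corresponding law for Hamiltonicity has remained unknown, although the undirected problem was solved by Condon, Espuny D\'iaz, Gir\~ao, K\"uhn and Osthus. We prove that if the arcs of the directed cube are added in random order, then with high probability a directed Hamilton cycle appears as soon as all in-degrees and out-degrees are positive. It follows that a random orientation of the cube is Hamiltonian with probability tending to $e^{-2}$. We also answer a question of Condon et al.\ in a strong form: for every fixed $p>0$, the $p$-percolated cube is typically made Hamiltonian by adding \emph{any} spanning subgraph of the cube with minimum degree at least a constant $k(p)$. The least such constant has order $\log(1/p)$ as $p\to0$.
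\end{abstract}

\section{Introduction}\label{sec:intro}

Our subject is the appearance of directed Hamilton cycles in random substructures of the hypercube. The cube $Q^n$ has vertex set $\F_2^n$, with two vertices adjacent when they differ in one coordinate. The directed cube $\dQ^n$ is obtained by replacing each edge with two opposite arcs. Keeping each edge of $Q^n$, or each arc of $\dQ^n$, independently with probability $p$ gives the random graph $Q^n_p$ and the random digraph $\dQ^n_p$. A digraph $D$ is Hamiltonian if some directed cycle passes through all its vertices, and $\delta^0(D)$ denotes the least of its in-degrees and out-degrees.

The undirected model has a long history. Burtin~\cite{Burtin} and Erd\H{o}s and Spencer~\cite{ES} located the threshold for connectivity of $Q^n_p$ at $p=1/2$, and Bollob\'as~\cite{Bollobas} showed that perfect matchings appear at the same point. His question from the 1980's about Hamilton cycles was settled by Condon, Espuny D\'iaz, Gir\~ao, K\"uhn and Osthus~\cite{CEGKO}: when the edges of $Q^n$ are added in random order, the graph w.h.p.\footnote{An event holds with high probability (w.h.p.) if its probability is $1-o(1)$ as the dimension of the cube grows.}\ becomes Hamiltonian as soon as its minimum degree reaches $2$. They also found almost spanning cycles for every fixed $p>0$. See~\cite{ADEKKL,Anastos} for long cycles when $p$ has order $1/n$.

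Less is known about $\dQ^n_p$. Bollob\'as, Gotsman and Shamir~\cite{BGS} proved that for $p=\frac12+\frac{\alpha}{2n}$ it is strongly connected with probability tending to $\exp(-2e^{-\alpha})$. For Hamiltonicity, the best bound we know of comes from combining~\cite{CEGKO} with the coupling of McDiarmid~\cite{McDiarmid}. This requires $Q^n_p$ to have minimum degree at least $2$, that is, $\alpha-\log n\to\infty$. It therefore misses the whole window in which the last sources and sinks of $\dQ^n_p$ disappear. For the same reason it says nothing about a random orientation of $Q^n$, which corresponds to $\alpha=0$.

We show that sources and sinks are typically the only obstruction.

\begin{maintheorem}\label{thm-hit}
Fix $k\ge1$ and add the arcs of $\dQ^n$ one by one in a uniformly random order. Then w.h.p.\ the first digraph in this process with $\delta^0\ge k$ contains $k$ arc-disjoint directed Hamilton cycles.
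\end{maintheorem}

\begin{maintheorem}\label{thm-orient}
For fixed $\alpha\in\mathbb{R}$ and $p=\frac12+\frac{\alpha}{2n}$, the probability that $\dQ^n_p$ is Hamiltonian tends to $\exp(-2e^{-\alpha})$. A uniformly random orientation of $Q^n$ is Hamiltonian with probability tending to $e^{-2}$, and w.h.p.\ it is Hamiltonian if and only if it has no source and no sink.
\end{maintheorem}

The same method resolves a problem on random perturbations. It was shown in~\cite{CEGKO} that for fixed $p,c>0$ and a given spanning $H\subset Q^n$ with minimum degree at least $cn$, the union $H\cup Q^n_p$ is w.h.p.\ Hamiltonian. The authors asked~\cite[Section~1.5]{CEGKO} whether this holds for all such $H$ simultaneously, so that $H$ may be chosen after seeing the random graph. They proved a statement of this kind, with minimum degree $2$, for $p=1/2-\epsilon$ and some small $\epsilon>0$. We prove that the answer is positive, that a constant minimum degree suffices for every $p$, and that for each constant the threshold is determined by the smallest local obstruction.

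To describe these obstructions, call a pair $(v,+)$ or $(v,-)$ a \emph{stub} at the vertex $v$. An arc $u\to v$ \emph{covers} the stubs $(u,+)$ and $(v,-)$, and the \emph{degree} of a stub in a digraph is the number of arcs covering it. A (directed) \emph{linear forest} is a union of vertex-disjoint (directed) paths of positive length. Its \emph{interior} vertices are those that are not ends of these paths. Minimizing over cubes of all dimensions $r$, we define:
\begin{itemize}
\item $f(k)$ is the least size of a set $A$ of stubs, all of degree at least $k$ in some $H\subset\dQ^r$, such that no directed linear forest in $H$ covers $A$;
\item $g(k)$ is the least size of a set $S$ of vertices, all of degree at least $k$ in some $H\subset Q^r$, such that no linear forest in $H$ contains $S$ in its interior.
\end{itemize}

\begin{maintheorem}\label{thm-univ}
Fix $k\ge1$ and $0<p<1$.
\begin{enumerate}[(a)]
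\item Let $D\sim\dQ^n_p$. If $p>1-2^{-1/f(k)}$, then w.h.p.\ $D\cup H$ is Hamiltonian for every spanning $H\subset\dQ^n$ with $\delta^0(H)\ge k$. If $p<1-2^{-1/f(k)}$, then w.h.p.\ this property fails.
\item Let $G\sim Q^n_p$. If $p>1-2^{-1/g(k)}$, then w.h.p.\ $G\cup H$ is Hamiltonian for every spanning $H\subset Q^n$ with $\delta(H)\ge k$. If $p<1-2^{-1/g(k)}$, then w.h.p.\ this property fails.
\end{enumerate}
Moreover, $f(1)=g(2)=2$, and $2^{k/6-1}<f(k)\le2g(k)\le2^k$ for all $k$.
\end{maintheorem}

Thus in both models the minimum degree needed is $\Theta(\log(1/p))$ as $p\to0$. The threshold for undirected graphs $H$ of minimum degree $2$ is $1-1/\sqrt2\approx0.293$.

Here is an outline of the argument, which consists of a covering stage and an extension stage. A percolated cube of any constant density has an exceptional set $X$, which meets every ball of logarithmic radius in a bounded number of vertices. The covering stage finds a directed linear forest $P$ with $X$ in its interior. This can be done greedily, except at stubs of bounded degree. Such stubs form small clusters, and these are handled by the minimum degree assumption. This is the only stage at which the value of $p$ matters.

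The extension stage (Theorem~\ref{thm-extend}) completes \emph{every} such forest to a Hamilton cycle. We group the vertices into columns, each consisting of two vertices that differ in the first coordinate, and we cut the cube into blocks of large constant dimension. Most blocks contain an almost spanning cycle with many \emph{ears}, which are short detours through a column that the cycle is free to skip (Lemma~\ref{lem-block}). After a local enlargement of $P$, Hall's theorem assigns ears to the columns that still lack arcs, and this gives a cycle factor containing $P$. Every new cycle in this factor passes through a column borrowed from an ear, so it can be merged with the cycle that lent the column. Finally, the block cycles are merged along a spanning tree of bounded degree. Since a column has one vertex of each parity, we never have to correct an imbalance between the two sides of the cube.

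Finding a cycle factor and then merging its cycles is a method that goes back to Karp~\cite{Karp} and Frieze~\cite{Frieze}; the latter proved the hitting time theorem for the complete digraph. Krivelevich, Lubetzky and Sudakov~\cite{KLS} set aside clusters of vertices with small in-degree or out-degree before obtaining the factor from Hall's theorem, as we do here. From~\cite{CEGKO} we take the idea of intersecting parallel layers of the cube, as well as the theorem on almost spanning cycles, which we apply inside each block.

The proofs occupy Section~\ref{sec:proof}, and Section~\ref{sec:concl} lists some remaining questions.

\section{Proofs of the main results}\label{sec:proof}

\subsection{Covering and extending}\label{sec:main}

Throughout, $n$ is sufficiently large, and distances and balls are taken in the full cube. A vertex set is \emph{$(K,r)$-sparse} if every ball of radius $r$ contains at most $K$ of its vertices. The extension stage is summarized by the following theorem, proved in Sections~\ref{sec:ears}--\ref{sec:assemble}. The random graph in it is undirected, but the paths of $P$ must be traversed in their given directions.

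\begin{theorem}\label{thm-extend}
For every $0<q\le1$ there is an integer $K=K(q)$ such that, for every fixed integer $L\ge1$, the graph $G\sim Q^n_q$ w.h.p.\ admits a $(K,2\log n)$-sparse vertex set $X$ with the following property. Let $P\subset\dQ^n$ be any directed linear forest such that $V(P)$ is $(L,\log n)$-sparse and $X$ lies in the interior of $P$. Then $P$ is contained in a directed Hamilton cycle of $\dQ^n$ whose other arcs all lie on edges of $G$.
\end{theorem}

For the covering stage we need three facts, which are proved in Section~\ref{sec:cover}.

\begin{proposition}\label{prop-cover}\leavevmode
\begin{enumerate}[(i)]
\item Fix integers $r,d\ge1$ and $0<p<1$ with $2(1-p)^r<1$. Then w.h.p.\ no ball of radius $\log n$ contains $r$ stubs of degree at most $d$ in $\dQ^n_p$. The same holds for vertices of degree at most $d$ in $Q^n_p$.
\item Let $X$ be $(K,2\log n)$-sparse, and let $P\subset\dQ^n$ be a directed linear forest whose arcs all meet $X$. Suppose that every stub at $X$ not covered by $P$ has degree greater than $3K$ in a digraph $D\subset\dQ^n$. Then, by adding arcs of $D$ that meet $X$, one can extend $P$ to a directed linear forest that has $X$ in its interior and has a $(3K,\log n)$-sparse vertex set.
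\item We have $f(1)=g(2)=2$ and $2^{k/6-1}<f(k)\le2g(k)\le2^k$ for all $k\ge1$.
\end{enumerate}
\end{proposition}

Given these two statements, the main theorems are proved as follows.

\begin{proof}[\textbf{\emph{Proof of Theorem~\ref{thm-hit}}}]
Order the arcs by independent uniform labels in $[0,1]$. Let $H$ be the first digraph with $\delta^0\ge k$, and let $D\sim\dQ^n_{2/5}$ consist of the arcs with label at most $2/5$. The number of vertices of out-degree zero in $D$ is distributed as $\bin(2^n,(3/5)^n)$. It is w.h.p.\ positive, and then $D\subset H$.

Color the edges of $Q^n$ independently and uniformly with $k$ colors. Let $G_i$ consist of the edges of color $i$ both of whose arcs are in $D$, so that $G_i\sim Q^n_q$ with $q=4/(25k)$. Apply Theorem~\ref{thm-extend} to each $G_i$ with $K=K(q)$ and $L=3kK$. The union $X$ of the $k$ resulting sets is $(kK,2\log n)$-sparse.

Call a stub light if its degree in $D$ is at most $L+k$. Since $2(3/5)^2<1$, Proposition~\ref{prop-cover}(i) shows that w.h.p.\ any two light stubs are at distance greater than $\log n$. For each light stub at $X$ choose $k$ arcs of $H$ covering it, and put one of them in each of $P_1,\ldots,P_k$. These are arc-disjoint directed linear forests. Extend them one after another by Proposition~\ref{prop-cover}(ii), using for $P_i$ the arcs of $D$ that are in none of the other forests. This is possible because the other forests contain at most $k-1$ arcs covering any given stub.

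Theorem~\ref{thm-extend} now extends $P_i$ to a directed Hamilton cycle $C_i\subset H$ by means of edges of $G_i$. An arc of $C_i$ that meets $X$ belongs to $P_i$, as $X$ is interior to $P_i$. An arc of $C_i$ that misses $X$ lies on an edge of color $i$. Hence $C_1,\ldots,C_k$ are arc-disjoint.
\end{proof}

\begin{proof}[\textbf{\emph{Proof of Theorem~\ref{thm-orient}}}]
Let $W$ count the stubs of degree zero in $\dQ^n_p$, and fix $r\ge1$. All but $O(n2^{(r-1)n})$ of the ordered $r$-tuples of distinct stubs have their vertices at pairwise distance at least $2$. Each of these tuples consists of stubs of degree zero with probability $(1-p)^{rn}$, and each of the others does so with probability $O((1-p)^{rn})$. As $2^{n+1}(1-p)^n\to2e^{-\alpha}$, the method of moments shows that $W$ is asymptotically Poisson with mean $2e^{-\alpha}$. By Theorem~\ref{thm-hit} and the coupling by labels, w.h.p.\ $\dQ^n_p$ is Hamiltonian if and only if $W=0$. This proves the first assertion.

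The same moment computation applies to a random orientation, which therefore has no source and no sink with probability $e^{-2}+o(1)$. It remains to show that it is at least as likely as $\dQ^n_{1/2}$ to be Hamiltonian. We use McDiarmid's argument~\cite{McDiarmid}, passing from $\dQ^n_{1/2}$ to the random orientation one edge at a time. When the law of an edge $e$ is changed, condition on the arcs at all other edges. We may assume that these arcs contain no Hamilton cycle. A Hamilton cycle uses at most one of the two arcs at $e$. According as none, exactly one or each of these arcs completes a Hamilton cycle, the probability of Hamiltonicity is $0$, $1/2$ or $3/4$ before the change, and $0$, $1/2$ or $1$ after it. So the probability never decreases.
\end{proof}

\begin{proof}[\textbf{\emph{Proof of Theorem~\ref{thm-univ}}}]
The last assertion is Proposition~\ref{prop-cover}(iii). For (a), write $f=f(k)$ and suppose first that $2(1-p)^f<1$. The edges with both arcs in $D$ form a graph distributed as $Q^n_{p^2}$. Apply Theorem~\ref{thm-extend} to it, with $K=K(p^2)$ and $L=3K$, to obtain $X$. Let $A$ be the set of stubs at $X$ of degree at most $3K$ in $D$. Join two members of $A$ if their vertices are at distance at most $2$, and call the resulting components clusters. A cluster of size at least $f$ would have $f$ members in a ball of radius $2f$. So by Proposition~\ref{prop-cover}(i), w.h.p.\ all clusters have fewer than $f$ members.

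Now let $H$ be arbitrary with $\delta^0(H)\ge k$. By the definition of $f$, each cluster is covered by a directed linear forest in $H$, from which we delete all arcs that cover no member of the cluster. Distinct clusters are at distance at least $3$, so these forests are vertex-disjoint. Extend their union first by Proposition~\ref{prop-cover}(ii) and then by Theorem~\ref{thm-extend}. The result is a Hamilton cycle of $D\cup H$.

Suppose next that $2(1-p)^f>1$. Take $A$ and $H_0\subset\dQ^r$ attaining the minimum in the definition of $f(k)$, and place them in the first $r$ coordinates of $\dQ^n$. Consider the $2^{n-r-1}$ vectors $w$ of even weight that vanish on these coordinates. The events that $D$ has no arc covering a member of $A+w$ depend on disjoint sets of arcs, and each has probability at least $(1-p)^{fn}$. Hence w.h.p.\ one of them occurs. For this $w$, let $H$ consist of $H_0+w$ and all arcs that cover no member of $A+w$. Every stub outside $A+w$ has degree at least $n-f$ in $H$, so $\delta^0(H)\ge k$. If $D\cup H$ had a Hamilton cycle, then its at most $f$ arcs covering $A+w$ would form a directed linear forest in $H_0+w$. This contradicts the choice of $A$ and $H_0$.

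Part (b) is proved in the same way, with vertices in place of stubs and $g(k)$ in place of $f(k)$. Above the threshold, apply Theorem~\ref{thm-extend} to $G$ itself. Each cluster of vertices of $X$ of degree at most $3K$ has fewer than $g(k)$ members, so it is interior to a linear forest in $H$ whose edges all meet it. Orient the paths of these forests arbitrarily and continue as before, regarding each edge of $G$ as two arcs. Below the threshold, w.h.p.\ a translate $S+w$ of a smallest obstruction $(S,H_0)$ consists of isolated vertices of $G$. We then let $H$ consist of $H_0+w$ and all edges that miss $S+w$.
\end{proof}

\subsection{Covering small sets of stubs}\label{sec:cover}

We use two classical results. First, any $w\ge1$ vertices of a cube span at most $\frac12w\log_2w$ edges~\cite{Hart}. Second, if a bipartite graph has a matching saturating a subset $A^+$ of one side and a matching saturating a subset $A^-$ of the other side, then it has a matching saturating $A^+\cup A^-$~\cite{MD}.

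\begin{proof}[\textbf{\emph{Proof of Proposition~\ref{prop-cover}}}]
(i) At least $rn-r^2$ arcs of $\dQ^n$ cover one of $r$ given stubs. If all these stubs have degree at most $d$, then at most $rd$ of the arcs are present. This has probability at most $n^{O(1)}(1-p)^{rn}$. There are $2^ne^{o(n)}$ ways to choose a ball and $r$ stubs in it, so a union bound applies. The undirected case is identical.

(ii) As long as $P$ is a linear forest whose arcs all meet $X$, the set $X\cup V(P)$ consists of $X$ and at most two neighbors of each vertex of $X$. It is therefore $(3K,\log n)$-sparse. Consequently, any uncovered stub at $X$ is covered by an arc of $D$ whose other end is outside $X\cup V(P)$. Adding this arc leaves $P$ a directed linear forest. Repeat until all stubs at $X$ are covered.

(iii) Let $S$ be the set of vertices of even weight in $Q^k$. A linear forest in $Q^k$ with $S$ in its interior would have $2^k$ edges on at most $2^k$ vertices, which is impossible. So $g(k)\le2^{k-1}$. Taking both stubs at each vertex of an undirected obstruction, and both arcs on each edge, gives $f(k)\le2g(k)$. Clearly $f(1),g(2)\ge2$, so both equal $2$.

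For the lower bound, let $A$ be a set of at most $2^{k/6-1}$ stubs, each of degree at least $k$ in $H\subset\dQ^r$. Choose a uniformly random vertex $o$, and keep an arc $u\to v$ of $H$ if $\dist(o,v)>\dist(o,u)$. The kept arcs form an acyclic digraph. The arcs covering a given stub change distinct coordinates, so they are kept independently with probability $1/2$. By Hoeffding's inequality, a member of $A$ retains at most $k/4$ arcs with probability at most $e^{-k/8}$. Since $|A|e^{-k/8}<1$, we can fix $o$ so that every member of $A$ retains more than $k/4$ arcs.

View the kept arcs as a bipartite graph between positive and negative stubs. Suppose that a set $T\subset A$ of stubs of one sign has fewer than $|T|$ neighbors. Then fewer than $2|T|$ vertices of the cube span more than $k|T|/4$ edges. But they span at most $|T|\log_2(2|T|)\le k|T|/6$ edges, a contradiction. By Hall's theorem there are matchings saturating the positive and the negative members of $A$, and hence there is one saturating $A$. Its arcs form an acyclic digraph with all in-degrees and out-degrees at most $1$, that is, a directed linear forest covering $A$.
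\end{proof}

\subsection{Cycles with ears in a small cube}\label{sec:ears}

Edges and arcs that change the first coordinate are called \emph{vertical}. A \emph{column} is a pair of vertices $\{(0,y),(1,y)\}$, which we identify with $y$. Thus the columns form a cube of one dimension less. Let $C$ be a directed cycle whose arcs lie on edges of a graph $G$. An \emph{ear} of $C$ is a subpath
\[
(a,w)\to(a,z)\to(1-a,z)\to(1-a,w)
\]
such that the vertical edge of the column $w$ also belongs to $G$. We call $z$ the \emph{tip} of the ear and $w$ its \emph{base}. To \emph{shortcut} the ear is to replace it with the arc $(a,w)\to(1-a,w)$.

We will produce cycles with many ears from the following result.

\begin{theorem}[{\cite[Theorem~1.2]{CEGKO}}]\label{thm-almost}
For all fixed $\eta,p\in(0,1]$, the graph $Q^t_p$ contains a cycle of length at least $(1-\eta)2^t$ with probability tending to $1$ as $t\to\infty$.
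\end{theorem}

\begin{lemma}\label{lem-block}
Let $0<q\le1$ and $\gamma=q^{20}/256$. For every $\epsilon>0$ and $M\ge1$ there are an integer $t$ and a randomized rule with the following properties. Given $G\sim Q^{t+2}_q$, the rule returns either nothing or a directed cycle $C$ on edges of $G$. The vertex set of $C$ is a union of columns, and $C$ comes with a family of vertex-disjoint ears, colored red and blue, at least $\gamma2^t$ of which are blue. Furthermore:
\begin{enumerate}[(i)]
\item each column lies on $C$ with probability at least $1-\epsilon$;
\item each vertical arc is the middle arc of a red ear with probability at least $\gamma$;
\item for each set $\Lambda$ of at least $\gamma2^t$ vertical arcs, with probability at least $1-\epsilon$ there are at least $M$ middle arcs of blue ears in $\Lambda$.
\end{enumerate}
\end{lemma}

\begin{proof}
In this proof asymptotics refer to $t\to\infty$. Write the vertices as $(a,b,x)$ with $a,b\in\F_2$ and $x\in\F_2^t$. The edges of $Q^t$ present in all four layers $(a,b)$ form a graph distributed as $Q^t_{q^4}$. Choose the sequence $Z=(x_1,\ldots,x_N)$ uniformly among its longest paths. By Theorem~\ref{thm-almost}, $N=(1-o(1))2^t$ with probability $1-o(1)$. We abbreviate $(a,b,x_i)$ to $(a,b,i)$.

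Call $x$ \emph{full} if $G$ contains all four edges of the square $\F_2^2\times\{x\}$. These events have probability $q^4$ and are independent of each other and of $Z$. Independently, mark each $x$ with probability $1/2$ and give it a uniformly random label from $\F_2\times\{\text{red},\text{blue}\}$. An index $2\le i\le N-4$ is a \emph{joint} if $x_{i-1},\ldots,x_{i+3}$ are full, $x_i$ is marked, and $x_{i+1},\ldots,x_{i+4}$ are unmarked. Its label is that of $x_i$. Given $Z$, each such index is a joint with a specified label with probability $q^{20}/128=2\gamma$. Let $i_1<\cdots<i_r$ be the joints. Consecutive joints differ by at least $5$. If $r<2$, return nothing.

\emph{The cycle.} Begin with the two directed cycles, one for each $b\in\F_2$,
\[
(b,b,i_1+1)\to\cdots\to(b,b,i_r)\to(1-b,b,i_r)\to\cdots\to(1-b,b,i_1+1)\to(b,b,i_1+1).
\]
To \emph{tie} at a joint $i$ is to replace the arcs
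\[
(0,0,i+2)\to(0,0,i+3)\quad\text{and}\quad(0,1,i+3)\to(0,1,i+2)
\]
with $(0,0,i+2)\to(0,1,i+2)$ and $(0,1,i+3)\to(0,0,i+3)$. Tying at $i_1$ merges the two cycles. Now treat $i=i_2,\ldots,i_{r-1}$ in this order. If $i$ has label $(b,c)$, replace the arcs
\[
(b,b,i)\to(b,b,i+1)\quad\text{and}\quad(1-b,b,i+1)\to(1-b,b,i)
\]
with the vertical arcs
\begin{equation}\label{eq-rungs}
(b,b,i)\to(1-b,b,i)\quad\text{and}\quad(1-b,b,i+1)\to(b,b,i+1).
\end{equation}
Earlier changes involved only indices up to $i-2$. So this step splits off a cycle on the vertices $(a,b,j)$ with $a\in\F_2$ and $i<j\le i_r$. Then tie at $i$. The two arcs removed by the tie lie on different cycles, so we again have a single cycle.

Let $C$ be the final cycle. It uses only edges of $G$, and its vertices are all those with index in $(i_1,i_r]$. The arcs~\eqref{eq-rungs} are the middle arcs of two ears of $C$, with bases $(b,x_{i-1})$ and $(b,x_{i+2})$. Give both ears the color $c$. All the ears obtained in this way are vertex-disjoint. The rule returns $C$ if at least $\gamma2^t$ of them are blue, and nothing otherwise.

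\emph{The estimates.} Fix a color $c$ and a set $\Lambda$ of vertical arcs, and condition on a path $Z$ with $N=(1-o(1))2^t$. All but $o(2^t)$ arcs of $\Lambda$ lie in columns $(b,x_j)$ with $3\le j\le N-4$. Each of these arcs has one of the forms in~\eqref{eq-rungs} for a unique $i\in\{j-1,j\}$. Associate with it the event that $i$ is a joint with label $(b,c)$. This event has probability $2\gamma$ and depends only on the data at $x_{j-2},\ldots,x_{j+4}$. So the number of these events that occur has variance $O(2^t)$. At most four arcs are associated with $i_1$ or $i_r$. By Chebyshev's inequality, with probability $1-o(1)$, uniformly in $\Lambda$,
\begin{equation}\label{eq-count}
\#\{\text{middle arcs of ears of color $c$ in $\Lambda$}\}\ge2\gamma|\Lambda|-o(2^t).
\end{equation}
Taking all vertical arcs for $\Lambda$ shows that $C$ is returned with probability $1-o(1)$. Then (iii) follows from~\eqref{eq-count} for large $t$.

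The law of the output is invariant under translations of $\F_2^t$. Apply~\eqref{eq-count} to the $2^t$ translates of a given vertical arc and take expectations. This shows that the arc is the middle arc of a red ear with probability at least $2\gamma-o(1)$, which gives (ii). Finally, with probability $1-o(1)$ there is a joint among the first $t$ indices and one among the last $t$, since each of these ranges contains $\Omega(t)$ independent trials. So $C$ misses an expected fraction $o(1)$ of the columns, and (i) follows from translation invariance.
\end{proof}

\subsection{Locating the exceptional vertices}\label{sec:exceptional}

Fix $q$ and $L$ as in Theorem~\ref{thm-extend}, and put
\[
\gamma=q^{20}/256,\qquad\beta=\gamma q^2/8,\qquad\epsilon=8^{-1/\beta},\qquad\ell=\lceil2/\beta\rceil.
\]
Choose $M$ with $\P(\bin(M,q^2)<7)\le\epsilon$, take $t$ from Lemma~\ref{lem-block}, and set $K=\ell2^{t+2}$. These constants depend only on $q$. Let $m=n-t-2$ and $G\sim Q^n_q$.

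For a column $y\in\F_2^{n-1}$ and $s\in\F_2$, let $y^s$ be the vertex of $y$ whose weight has parity $s$. The \emph{type} of an arc is the parity of its tail. The arcs of type $s$ in $\dQ^n$ are exactly the arcs $y^s\to z^{1-s}$ in which the columns $y$ and $z$ are equal or adjacent. The type of an ear is that of its middle arc. Let $G^*$ be the graph on the columns in which adjacent columns are joined if both edges between them are in $G$. Then $G^*\sim Q^{n-1}_{q^2}$.

Call the last $m$ coordinates \emph{outer}. Two columns are \emph{outer neighbors} if they differ in a single coordinate and this coordinate is outer. Fixing the outer coordinates partitions $Q^n$ into \emph{blocks} of dimension $t+2$, which we regard as the vertices of $Q^m$. Apply the rule of Lemma~\ref{lem-block} independently in every block. The outcomes are independent of each other and of all edges between blocks. We make the following definitions.
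\begin{itemize}
\item A block is \emph{active} if the rule returns a cycle in it. A column is \emph{missed} if it lies on no returned cycle.
\item A red ear with tip $z$ is \emph{available} to a column $y$ if $z$ is an outer neighbor of $y$ and $yz\in G^*$. The column $y$ is \emph{poor} if, for some $s$, fewer than $4\beta m$ red ears of type $s$ are available to it.
\item A \emph{link} between two adjacent blocks is an edge of $G^*$ between them whose ends are the tips of two blue ears of the same type. The graph $\Gamma$ has the active blocks as vertices, and joins two of them if there are at least $7$ links between them.
\end{itemize}
The exceptional set $X$ is the union of all blocks that contain a poor column.

\begin{lemma}\label{lem-typical}
The following statements hold w.h.p.
\begin{enumerate}[(i)]
\item Every column has at most $\beta m$ missed outer neighbors.
\item The set $X$ is $(K,2\log n)$-sparse.
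\item Any two active blocks at distance at most $3$ in $Q^m$ are joined in $\Gamma$ by at least $2m/3$ internally disjoint paths of length at most $5$.
\item Let $y\ne z$ be columns at distance at most $L$, neither of them poor, and let $W$ be a set of at most $\beta m/2$ columns. Then $G^*$ has a path from $y$ to $z$, of length between $5$ and $L+4$, with no interior column in $W$.
\end{enumerate}
\end{lemma}

\begin{proof}
We write $e_j$ for the unit vector in coordinate $j$.

(i) The outer neighbors of a column lie in distinct blocks. So the statement fails at a given column with probability at most $2^m\epsilon^{\beta m}=4^{-m}$, and there are $2^{n-1}$ columns.

(ii) Fix columns $y_1,\ldots,y_\ell$ in distinct blocks $B_1,\ldots,B_\ell$, and types $s_1,\ldots,s_\ell$. For each $i$, discard the outer coordinates $j$ for which $B_i+e_j$ equals or is adjacent to some $B_{i'}$ with $i'\ne i$. At most $2\ell$ coordinates are discarded for each $i$. For each remaining pair $(i,j)$ consider the event that $y_i+e_j$ is the tip of a red ear of type $s_i$ available to $y_i$. These events involve distinct blocks and distinct edges between blocks, so they are independent. Each has probability at least $\gamma q^2=8\beta$, by Lemma~\ref{lem-block}(ii). By Chernoff's bound, the probability that every $y_i$ has fewer than $4\beta m$ available red ears of type $s_i$ is at most
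\[
\P\big(\bin(m-2\ell,8\beta)<4\beta m\big)^\ell\le e^{-\beta m\ell/2}\le e^{-m}.
\]
There are $2^ne^{o(n)}$ choices of the $y_i$ and $s_i$ for which $B_1,\ldots,B_\ell$ meet a common ball of radius $2\log n$. Hence w.h.p.\ every such ball meets fewer than $\ell$ blocks of $X$.

(iii) Condition on any outcome in an active block $B$, and let $B'$ be adjacent to $B$. Each blue ear of $B$ determines a vertical arc of the same type in the column of $B'$ adjacent to its tip. Apply Lemma~\ref{lem-block}(iii) to these arcs, and then expose the edges between the two blocks. By the choice of $M$,
\begin{equation}\label{eq-link}
\P(BB'\notin\Gamma\mid\text{the outcome in }B)\le2\epsilon.
\end{equation}
Now fix a geodesic $B_0,\ldots,B_r$ in $Q^m$ with $1\le r\le3$, and condition on outcomes for which $B_0$ and $B_r$ are active. For each of the $m-r$ outer coordinates $j$ not used by the geodesic, consider the path
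\[
B_0,\ B_0+e_j,\ B_1+e_j,\ \ldots,\ B_r+e_j,\ B_r.
\]
These paths are internally disjoint, and they belong to $\Gamma$ independently. If one of them does not, then its first missing edge starts at an active block. By~\eqref{eq-link}, applied from $B_r$ in the case of the last edge, this has probability at most $10\epsilon$. So more than $m/4$ of the paths fail with probability at most $2^m(10\epsilon)^{m/4}\le4^{-m}$. Take a union bound over the $O(2^mm^3)$ pairs of blocks.

(iv) For each pair $y\ne z$ at distance at most $L$, fix a geodesic from $y$ to $z$, and let $S$ be the set of coordinates in which they differ. For distinct $i,j\notin S$, let $R_{ij}$ be the path
\[
y+e_i,\ y+e_i+e_j,\ \ldots,\ z+e_i+e_j,\ z+e_j,
\]
whose middle part is the translated geodesic. For a column $v$, let $\sigma(v)$ be the set of coordinates outside $S$ in which $v$ differs from $y$. Every column $v$ of $R_{ij}$ satisfies $\emptyset\ne\sigma(v)\subset\{i,j\}$, and every edge of $R_{ij}$ has an end with $\sigma(v)=\{i,j\}$.

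Let $I$ and $J$ be disjoint sets of $\lceil\beta m\rceil$ coordinates each, both avoiding $S$. By the last observation, the paths $R_{ij}$ with $(i,j)\in I\times J$ are edge-disjoint. So the probability that none of them lies in $G^*$ is at most $(1-q^{2(L+2)})^{\beta^2m^2}$. There are at most $16^n$ choices of $(y,z,I,J)$. Hence w.h.p.\ for every choice one of these paths lies in $G^*$.

Assume this, and let $y,z,W$ be as in the statement. Each of $y$ and $z$ has edges of $G^*$ in at least $4\beta m$ coordinates. Exclude the coordinates in $S$, and those in $\sigma(w)$ for every $w\in W$ with $|\sigma(w)|\le2$. At most $L+\beta m$ coordinates are excluded. From those remaining for $y$ and for $z$ we can choose disjoint sets $I$ and $J$, respectively, of size $\lceil\beta m\rceil$. A path $R_{ij}\subset G^*$ with $(i,j)\in I\times J$ avoids $W$, and together with $y$ and $z$ it forms the required path.
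\end{proof}

\subsection{From a linear forest to a Hamilton cycle}\label{sec:assemble}

The rest of the argument is deterministic. Cycles will be merged by the following operation. Suppose that $yz\in G^*$ and that the vertical arcs $y^s\to y^{1-s}$ and $z^s\to z^{1-s}$ lie on two disjoint directed cycles. \emph{Switching} at $yz$ replaces them with $y^s\to z^{1-s}$ and $z^s\to y^{1-s}$. The new arcs lie on edges of $G$, and the two cycles become one. We also need a theorem of Win.

\begin{theorem}[\cite{Win}]\label{thm-win}
Let $d\ge2$ be an integer and let $J$ be a connected graph. If $J-S$ has at most $(d-2)|S|+2$ components for every $S\subset V(J)$, then $J$ has a spanning tree of maximum degree at most $d$.
\end{theorem}

\begin{proof}[\textbf{\emph{Proof of Theorem~\ref{thm-extend}}}]
Assume the conclusions of Lemma~\ref{lem-typical}, so that in particular $X$ is $(K,2\log n)$-sparse. Let $P$ be a forest as in the theorem. All implicit constants below depend only on $q$ and $L$.

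For a set $F$ of arcs and $s\in\F_2$, let $\pi_s(F)$ be the digraph on the columns that has an arc $y\to z$ whenever $y^s\to z^{1-s}$ belongs to $F$. Vertical arcs become loops. Note that $F$ is a union of disjoint directed cycles spanning a set $Y$ of columns exactly when both $\pi_0(F)$ and $\pi_1(F)$ are permutations of $Y$.

\medskip\noindent\emph{Step 1: closing the projected paths.}
Each component of $\pi_s(P)$ is an isolated column with no loop, a directed cycle (possibly a loop), or a directed path of positive length. Since $V(P)$ is $(L,\log n)$-sparse, a path component has at most $L$ columns. Its ends are not poor, because every column in $X$ has in-degree and out-degree $1$ in $\pi_s(P)$.

Treat the path components of $\pi_0(P)$ and $\pi_1(P)$ one at a time. For a component of $\pi_s(P)$ running from $z$ to $y$, choose a path $y=y_0,y_1,\ldots,y_r=z$ in $G^*$, with $5\le r\le L+4$, whose interior columns meet neither $P$ nor any path chosen earlier. Add the arcs $y_i^s\to y_{i+1}^{1-s}$ for $0\le i<r$.

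Such a path exists by Lemma~\ref{lem-typical}(iv), since only $O(1)$ forbidden columns lie within distance $L+4$ of $y$. Indeed, an earlier path that comes this close starts within distance $2L+8$ of $y$, at a column meeting $P$. There are at most $L$ such columns, and each starts at most two paths.

Let $P'\supset P$ be the resulting set of arcs. Each $\pi_s(P')$ consists of disjoint directed cycles and isolated columns. On the other hand, \emph{$P'$ itself contains no directed cycle}. To see this, note that each added arc has an end in an interior column of its path, and this end meets no other arc of $P'$. Finally, the count just given shows that every ball of radius $t+7$ contains $O(1)$ vertices of $P'$.

Call a block \emph{spoiled} if it meets $P'$, and \emph{surviving} if it is active and not spoiled. Then
\begin{equation}\label{eq-spoiled}
\text{there are $O(1)$ spoiled blocks within distance $5$ of any block.}
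\end{equation}
We keep only the cycles of surviving blocks. Let $U$ be the set of columns on none of these cycles. It contains every column meeting $P'$.

\medskip\noindent\emph{Step 2: a cycle factor.}
A \emph{demand} is a pair $(y,s)$ such that $y\in U$ and $y$ meets no arc or loop of $\pi_s(P')$. Such a column $y$ lies outside $X$, so it is not poor. Form a bipartite graph by joining $(y,s)$ to the red ears of type $s$ that are available to $y$ and lie in surviving blocks. By~\eqref{eq-spoiled}, each demand has degree at least $4\beta m-O(1)\ge2\beta m$. The degree of an ear is at most the number of outer neighbors of its tip in $U$. By Lemma~\ref{lem-typical}(i) and~\eqref{eq-spoiled}, this is at most $\beta m+O(1)\le2\beta m$. Hall's theorem therefore assigns distinct ears to all the demands.

Shortcut every assigned ear, and let $T$ be the set of their tips. Form $F$ from $P'$ by adding, for each demand $(y,s)$ whose ear has tip $z$, the three arcs
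\begin{equation}\label{eq-three}
y^s\to z^{1-s},\qquad z^{1-s}\to z^s,\qquad z^s\to y^{1-s}.
\end{equation}
They lie on edges of $G$. They contribute a $2$-cycle on $y,z$ to $\pi_s(F)$ and a loop at $z$ to $\pi_{1-s}(F)$. Hence both projections of $F$ are permutations of $U\cup T$. The cycles of $F$ and the shortened cycles of the surviving blocks thus partition $V(Q^n)$.

\medskip\noindent\emph{Step 3: merging the cycles of $F$ into the block cycles.}
Since $P'$ is acyclic, every cycle of $F$ contains an arc from some triple~\eqref{eq-three}. The triple is a path, so the cycle contains its vertical arc $z^{1-s}\to z^s$. Choose one such tip $z$ for each cycle of $F$, and let $w$ be the base of its ear. Then $wz\in G^*$, and the shortcut placed the arc $w^{1-s}\to w^s$ on a block cycle. Switch at $wz$.

The chosen ears are disjoint, so these switches can be made one after another, each absorbing one cycle of $F$. We are left with exactly one cycle for each surviving block. No arc of $P$ and no arc of a blue ear of a surviving block has been removed.

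\medskip\noindent\emph{Step 4: merging the block cycles.}
Let $\Gamma_0$ be the subgraph of $\Gamma$ induced by the surviving blocks. By Lemma~\ref{lem-typical}(i), every block has at least $(1-\beta)m$ active neighbors in $Q^m$. By~\eqref{eq-spoiled}, it therefore has a surviving neighbor.

We claim that at least $m/2$ edges of $\Gamma_0$ cross any partition of its vertices into two nonempty classes. Take a path in $Q^m$ from one class to the other, and replace each non-surviving block on it by a surviving neighbor. Two consecutive blocks in the new sequence lie in different classes, and their distance is at most $3$. By Lemma~\ref{lem-typical}(iii) and~\eqref{eq-spoiled}, they are joined in $\Gamma_0$ by at least $2m/3-O(1)\ge m/2$ internally disjoint paths. This proves the claim.

In particular, $\Gamma_0$ is connected. For nonempty $S\subset V(\Gamma_0)$, each component of $\Gamma_0-S$ sends at least $m/2$ edges to $S$. All degrees are at most $m$, so there are at most $2|S|$ components. By Theorem~\ref{thm-win}, $\Gamma_0$ has a spanning tree of maximum degree at most $4$.

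Choose a link for each edge of this tree so that no column is used twice. This can be done greedily: an edge has at least $7$ disjoint links, and each of the at most $6$ adjacent tree edges rules out at most one of them. Now switch at all the chosen links. As they correspond to the edges of a tree, each switch merges two different cycles. The outcome is a directed Hamilton cycle that contains $P$ and whose other arcs lie on edges of $G$.
\end{proof}

\section{Concluding remarks}\label{sec:concl}

We have shown that in the random process on the directed cube, and in a random orientation of the cube, Hamiltonicity is typically equivalent to the absence of sources and sinks. Orientations of $Q^n$ correspond to two-colorings of its edges, by recording the parity of each tail. So Theorem~\ref{thm-orient} also says that w.h.p.\ a randomly two-colored cube has a Hamilton cycle with alternating colors if and only if every vertex sees both colors.

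Theorem~\ref{thm-univ} reduces the thresholds for universality to the extremal functions $f$ and $g$, which we have determined only up to a constant in the exponent. Is $g(k)=2^{k-1}$ for every $k$? The analogous guess $f(k)=2^k$ is false. Delete two antipodal vertices of odd weight from $Q^4$. Each vertex of even weight still has three neighbors among the six remaining odd vertices, so seven positive stubs form an obstruction and $f(3)\le7$.

Our use of blocks of constant dimension requires $p$ to be bounded away from zero. It is natural to ask whether sources and sinks remain the main obstruction in the sparse range. Specifically, does $\dQ^n_{c/n}$ w.h.p.\ have a directed cycle missing at most $(2+\epsilon(c))e^{-c}2^n$ vertices, where $\epsilon(c)\to0$ as $c\to\infty$? Hitting times for Hamilton cycles with other prescribed orientations are also left open by our argument.

\begin{thebibliography}{99}

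\bibitem{Anastos}
M.~Anastos, Linear-length cycles in the supercritical percolated hypercube, arXiv:2611.05634 (2026).

\bibitem{ADEKKL}
M.~Anastos, S.~Diskin, J.~Erde, M.~Kang, M.~Krivelevich and L.~Lichev, Nearly spanning cycle in the percolated hypercube, arXiv:2505.04436 (2025).

\bibitem{Bollobas}
B.~Bollob\'as, Complete matchings in random subgraphs of the cube, \emph{Random Structures Algorithms} \textbf{1} (1990), 95--104.

\bibitem{BGS}
B.~Bollob\'as, C.~Gotsman and E.~Shamir, Connectivity and dynamics for random subgraphs of the directed cube, \emph{Israel J. Math.} \textbf{83} (1993), 321--328.

\bibitem{Burtin}
Yu.~D.~Burtin, The probability of connectedness of a random subgraph of an $n$-dimensional cube, \emph{Problemy Peredachi Informatsii} \textbf{13} (1977), 90--95.

\bibitem{CEGKO}
P.~Condon, A.~Espuny D\'iaz, A.~Gir\~ao, D.~K\"uhn and D.~Osthus, Hamiltonicity of random subgraphs of the hypercube, \emph{Mem. Amer. Math. Soc.}, no.~1534 (2024); arXiv:2007.02891.

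\bibitem{ES}
P.~Erd\H{o}s and J.~Spencer, Evolution of the $n$-cube, \emph{Comput. Math. Appl.} \textbf{5} (1979), 33--39.

\bibitem{Frieze}
A.~M.~Frieze, An algorithm for finding Hamilton cycles in random directed graphs, \emph{J. Algorithms} \textbf{9} (1988), 181--204.

\bibitem{Hart}
S.~Hart, A note on the edges of the $n$-cube, \emph{Discrete Math.} \textbf{14} (1976), 157--163.

\bibitem{Karp}
R.~M.~Karp, A patching algorithm for the nonsymmetric traveling-salesman problem, \emph{SIAM J. Comput.} \textbf{8} (1979), 561--573.

\bibitem{KLS}
M.~Krivelevich, E.~Lubetzky and B.~Sudakov, Longest cycles in sparse random digraphs, \emph{Random Structures Algorithms} \textbf{43} (2013), 1--15.

\bibitem{McDiarmid}
C.~McDiarmid, Clutter percolation and random graphs, \emph{Math. Programming Stud.} \textbf{13} (1980), 17--25.

\bibitem{MD}
N.~S.~Mendelsohn and A.~L.~Dulmage, Some generalizations of the problem of distinct representatives, \emph{Canad. J. Math.} \textbf{10} (1958), 230--241.

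\bibitem{Win}
S.~Win, On a connection between the existence of $k$-trees and the toughness of a graph, \emph{Graphs Combin.} \textbf{5} (1989), 201--205.

\end{thebibliography}
\end{document}
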